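\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ext}{{\textstyle\bigwedge}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Products and restrictions in the cohomology of arithmetic manifolds: a criterion by intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

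\begin{document}
\maketitle

\begin{abstract}
We determine which strongly primitive components occur in the cup-product of two strongly primitive classes of a compact arithmetic manifold, up to Hecke translation. For orthogonal, unitary and symplectic groups, and for all groups of Hermitian type, the only obstruction is the pointwise one in the exterior algebra. A similar criterion holds for restriction to subgroups. As the translate tends to infinity, the normalised square norm of each component tends to an integer, which is an intersection number in the complexified symmetric space. For $U(p,q)$ it is a product of two Littlewood--Richardson coefficients. The local ingredient is a branching theorem for Vogan--Zuckerman modules which holds for every pair of semisimple groups.
\end{abstract}

\section{Introduction}

Let $\bG$ be a connected reductive anisotropic group over $\Q$. We assume that $\bG(\R)$ has compact centre and that no $\Q$-simple factor of the adjoint group is compact at infinity. Let $G$ be the identity component of $\bG^{\rm der}(\R)$, $\theta$ a Cartan involution, $K$ its fixed group, $D=G/K$, and $\fg=\fk\oplus\fp$ the complexified Cartan decomposition. A subscript $0$ denotes the real form. Put $\bG(\Q)^+=\bG(\Q)\cap\bG(\R)^0$ and
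$$H^*(Sh^0\bG)=\varinjlim_\Gamma H^*(\Gamma\backslash D,\C),$$
where $\Gamma$ runs over the congruence subgroups of $\bG(\Q)^+$. Each $g\in\bG(\Q)$ gives an automorphism $g^*$ of this algebra.

An element $\xi\in i\fk_0$ splits $\fg$ as $\fu^-\oplus\fl\oplus\fu$, according to the sign of the eigenvalues of ${\rm ad}\,\xi$. Put $\fq=\fl\oplus\fu$, $\fq^-=\fl\oplus\fu^-$ and $R=R(\fq)=\dim\fu\cap\fp$. A basis vector $e(\fq)$ of $\Ext^R(\fu\cap\fp)$ generates an irreducible $K$-module $V(\fq)\subset\Ext^R\fp$. We call $\fq$ a {\it type} of degree $R$, and we identify two types with the same $V(\fq)$. By the work of Matsushima and of Vogan and Zuckerman \cite{VZ}, the cohomology is a sum of pieces indexed by the finitely many types. The piece of type $\fq$ begins in degree $R$, where it consists of the harmonic forms that vanish on $V(\fq)^\perp$. These are the {\it strongly primitive} classes of type $\fq$. For a class $\alpha$ of degree $R$, we write $\alpha_\fq$ for its component in this space.

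On a torus, a cup-product can be computed at a single point. How much of this survives for $\Gamma\backslash D$? In \cite{B3} Bergeron asks for conditions of linear algebra on two classes ensuring that $\alpha\wedge g^*\beta\neq0$ for some $g$, and he studies the case of theta series. The parallel question for restriction to a subgroup is the subject of his automorphic Lefschetz conjectures \cite{B2}.

Holomorphic classes were treated by Clozel \cite{Cl} and by Clozel and Venkataramana \cite{CV}. For Hermitian spaces, Venkataramana \cite{Ve} gave a sufficient condition in terms of the compact dual; see \cite{B1} for its combinatorics. It does not tell which types occur in the product. Harris and Li \cite{HL} showed that, for suitably isolated representations, such questions reduce to finding discrete components in the restriction of a unitary representation. This method gives virtual non-vanishing of products for $O(p,q)$, $p,q\geq2$, in total degree at most $p+q-3$ \cite{B2}, and for $SO(n,1)$ up to the middle degree \cite{BC}. The discrete components have been found family by family, using Kobayashi's discrete decomposability, the theta correspondence, or explicit models \cite{HL,B2,SpV}. For tensor products, discrete decomposability is essentially confined to the holomorphic and antiholomorphic cases \cite{KO}. Our aim is to give a necessary and sufficient condition, for all types at once.

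\paragraph{Intersection numbers.}
Let $X=G_\C/K_\C$ be the complexified symmetric space, with base point $o$. Let $Q^-$ be the parabolic subgroup with Lie algebra $\fq^-$. A type defines two smooth closed subvarieties of $X$,
$$Y_\fq=Q^-\cdot o,\qquad W_\fq=\exp(\fu)\cdot o=\exp(\fu\cap\fp)\cdot o .$$
The first has codimension $R$ and the second is an affine space of dimension $R$.

Let $H\subset G$ be a connected semisimple subgroup stable under $\theta$, and let $\iota:X_H\to X$ be the natural map. For types $\fq$ of $G$ and $\fq'$ of $H$ of the same degree, put
$$m(\fq,\fq')=\#\bigl(W_{\fq'}\cap\iota^{-1}(gY_\fq)\bigr),\qquad g\in G_\C\hbox{ general}.$$
This is an intersection number in the sense of the ring of conditions \cite{DP}. Let $A_\fq$ be the unitary representation of Vogan and Zuckerman, and $\omega_\fq:\Ext^R\fp\to A_\fq$ its cocycle of lowest degree, normalised as in Proposition \ref{crofton}.

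\begin{thm}\label{T1}
The harmonic part of the restriction of $\omega_\fq$ to $H$ is
$$\bigoplus_{R(\fq')=R(\fq)}m(\fq,\fq')^{1/2}\,\omega_{\fq'},$$
each non-zero term taking its values in an isometric copy of $A_{\fq'}$ inside $A_\fq$. The integer $m(\fq,\fq')$ is non-zero if and only if $V(\fq')$ is not orthogonal to $V(\fq)$ in $\Ext^R\fp$. In that case $A_{\fq'}$ occurs discretely in the restriction of $A_\fq$ to $H$.
\end{thm}

The pair $(G,H)$ need not be symmetric, and the restriction may have continuous spectrum. The condition says that $\fp=(\fu'\cap\fp_H)\oplus k(\fq^-\cap\fp)$ for some $k\in K$.

\paragraph{Statement of the results.}
We call a $\Q$-group {\it classical} if it is a product of restrictions of scalars, from totally real fields, of inner forms of special orthogonal groups, symplectic groups, or unitary groups of CM extensions. The norm $\|\alpha\|$ of a class is the $L^2$-norm of its harmonic representative for the invariant probability measure. If $\alpha$ is strongly primitive of type $\fq$ we put $|\alpha|=\|\alpha\|/\|\omega_\fq\|$. A sequence in $\bG(\Q)^+$ {\it tends to infinity} if the degree of its Hecke correspondence tends to infinity in each $\Q$-simple factor of the adjoint group.

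\begin{thm}\label{T2}
Assume that $\bG$ is classical or that $D$ is Hermitian. Let $\alpha_1,\alpha_2$ be non-zero strongly primitive classes of types $\fq_1,\fq_2$, and let $\fq$ be a type of degree $R(\fq_1)+R(\fq_2)$. The following are equivalent.
\begin{enumerate}
\item There is $g\in\bG(\Q)^+$ with $(\alpha_1\wedge g^*\alpha_2)_\fq\neq0$.
\item The space $V(\fq_1)\wedge V(\fq_2)$ is not orthogonal to $V(\fq)$.
\item The number $m(\fq_1,\fq_2;\fq)$ of points of $g_1Y_{\fq_1}\cap g_2Y_{\fq_2}\cap W_\fq$, for general $g_1,g_2\in G_\C$, is non-zero.
\end{enumerate}
If $a_n$ tends to infinity, then
$$\lim_n\,\bigl|(\alpha_1\wedge a_n^*\alpha_2)_\fq\bigr|^2=m(\fq_1,\fq_2;\fq)\,|\alpha_1|^2|\alpha_2|^2,$$
and the part of the class $\alpha_1\wedge a_n^*\alpha_2$ orthogonal to all strongly primitive classes tends to $0$.
\end{thm}

For $U(p,q)$ and $SO(p,q)$ the answer can be read from Young diagrams. Let $x_1\geq\dots\geq x_p$ and $y_1,\dots,y_q$ be the eigenvalues of $\xi$ on $\C^p$ and on $\C^q$. Following \cite{B2}, attach to $\fq$ the partitions $\lambda$ and $\nu$ whose $i$-th rows have lengths $\#\{j:x_i>y_j\}$ and $\#\{j:x_{p+1-i}<y_j\}$. In the orthogonal case $\lambda=\nu$. We write $c^\lambda_{\lambda_1\lambda_2}$ for the Littlewood--Richardson coefficients.

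\begin{thm}\label{T3}
In Theorem \ref{T2}, let $(\lambda_1,\nu_1)$, $(\lambda_2,\nu_2)$, $(\lambda,\nu)$ be the partitions of $\fq_1,\fq_2,\fq$.
\begin{enumerate}
\item If $G$ is $SU(p,q)$ up to compact factors, then
$m(\fq_1,\fq_2;\fq)=c^\lambda_{\lambda_1\lambda_2}\,c^\nu_{\nu_1\nu_2}$.
\item Let $\bG$ come from a special orthogonal group over a totally real field, of signature $(p,q)$ at one place and compact at the others, with $p+q$ odd. Some product $\alpha_1\wedge g^*\alpha_2$, $g\in\bG(\Q)$, has a non-zero strongly primitive component with partition $\lambda$ if and only if $c^\lambda_{\lambda_1\lambda_2}\neq0$.
\end{enumerate}
\end{thm}

For $p+q$ even, Theorem \ref{T2} still applies, but this rule has exceptions (\S\ref{LR}). The strongly primitive theta classes of \cite{B3} correspond to the rectangles $\lambda=(q^r)$, $\nu=(q^s)$.

Now let $\bH\subset\bG$ be a connected reductive $\Q$-subgroup, stable under $\theta$, such that $\bH(\R)$ has compact centre. Write ${\rm res}:H^*(Sh^0\bG)\to H^*(Sh^0\bH)$ for the restriction map.

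\begin{thm}\label{T4}
Assume that $\bH$ is classical, or that $D_H\subset D$ is a holomorphic embedding of Hermitian spaces. Let $\alpha\neq0$ be strongly primitive of type $\fq$ and level $\Gamma$, and let $\fq'$ be a type of $H$ of the same degree. There is $g\in\bG(\Q)^+$ with $({\rm res}\,g^*\alpha)_{\fq'}\neq0$ if and only if $V(\fq')$ is not orthogonal to $V(\fq)$. If $a_n$ tends to infinity, the mean of $|({\rm res}\,\gamma^*\alpha)_{\fq'}|^2$ over $\gamma\in\Gamma\backslash\Gamma a_n\Gamma$ tends to $m(\fq,\fq')\,|\alpha|^2$.
\end{thm}

Theorem \ref{T1} and the Hermitian cases, which include $E_6$ and $E_7$, use no trace formula. The other classical cases use the weak transfer to $GL(N)$ recalled in \S\ref{small}. Components that are not strongly primitive can be non-zero for particular $g$, and we do not determine when this happens.

\paragraph{Organisation of the article.}
Section 2 recalls the modules $A_\fq$ and the duality of Flensted-Jensen \cite{FJ}, which turns a matrix coefficient into a differential form on $X$.

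Section 3 proves Theorem \ref{T1}. The form attached to $\omega_\fq$ is an average of translates of the cycle $Y_\fq$. Restricting the representation then amounts to intersecting cycles, and taking the harmonic part amounts to degenerating them. The integral formula is a geometric version of those of \cite{FJ} and of Schmid and Vilonen \cite{SV}. Positivity of lowest $K$-type coefficients was studied by Sun \cite{Sun}. Degeneration to Borel-stable cycles is a standard tool for spherical varieties \cite{FMSS}.

Section 4 passes to arithmetic manifolds by the method of Burger and Sarnak \cite{BS} and Harris and Li \cite{HL}, and proves Theorems \ref{T2}, \ref{T3} and \ref{T4}.

\section{Cohomological representations and duality}

\paragraph{1. Forms.}
An $i$-form with values in a unitary representation $\tau$ of $G$ is a $K$-map $\eta:\Ext^i\fp\to\tau^\infty$. We give it the Hilbert--Schmidt norm. By Kuga's lemma the Laplacian $\Delta=dd^*+d^*d$ is minus the Casimir operator \cite[Ch.~II]{BW}. The {\it harmonic part} $\eta^0$ is the projection of $\eta$ on $\ker\Delta$. Forms on $\Gamma\backslash D$ are forms with values in $L^2(\Gamma\backslash\bG(\R)^0)$ fixed by the connected centre. Let $\cU(\fg)$ be the enveloping algebra, $\mathcal Z(\fg)$ its centre, and $\chi_0$ the infinitesimal character of the trivial representation.

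\paragraph{2. The modules $A_\fq$.}
Choose positive roots for $K$ containing those of $\fu\cap\fk$, so that $V(\fq)$ has highest weight $2\rho(\fu\cap\fp)$. We use the following results of \cite{VZ,Vo}.
\begin{itemize}
\item[(V1)] There is a unique irreducible $(\fg,K)$-module $A_\fq$ which has infinitesimal character $\chi_0$, contains $V(\fq)$, and has only $K$-types of highest weight $2\rho(\fu\cap\fp)$ plus a sum of weights of $\fu\cap\fp$. It is unitary.
\item[(V2)] The $K$-type $V(\fq)$ occurs once in $A_\fq$ and contains the image of every $K$-map $\Ext^i\fp\to A_\fq$. Such a map is zero for $i<R(\fq)$ and unique up to a scalar for $i=R(\fq)$.
\item[(V3)] An irreducible unitary representation carrying a non-zero harmonic form is some $A_\fq$. Distinct types have non-isomorphic $V(\fq)$.
\end{itemize}
In particular $\eta^0$ is the component of $\eta$ with infinitesimal character $\chi_0$.

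\paragraph{3. Flensted-Jensen duality.}
Let $U\subset G_\C$ be the compact form with Lie algebra $\fk_0+i\fp_0$. For $P\in\cU(\fg)$ let $\partial_P$ be the corresponding left-invariant holomorphic differential operator on $G_\C$. The complexification of the real Lie algebra of $G_\C$ is the direct sum of that of $U$ and of the holomorphic copy of $\fg$. The Poincar\'e--Birkhoff--Witt theorem therefore gives:
\begin{itemize}
\item[$(*)$] a real analytic function $f$ on $U\backslash G_\C$ is determined by the numbers $\partial_Pf(e)$.
\end{itemize}

Mostow's decomposition $G_\C=U\exp(\fp_0)\exp(i\fk_0)$ is an analytic diffeomorphism. If $x,y$ are $K$-finite vectors of a unitary representation $\tau$, we can thus define
\begin{equation}\label{F}
F_{x,y}(u\,e^Yk)=\langle\tau(e^{2Y})kx,ky\rangle\qquad(u\in U,\ Y\in\fp_0,\ k\in K_\C).
\end{equation}

\begin{lem}\label{dual}
Let $\tau$ be irreducible, with infinitesimal character $\chi$. Then $\partial_PF_{x,y}=F_{Px,y}$. There is an analytic function $\varphi_\chi$ on $G_\C$, depending only on $\chi$, such that
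\begin{equation}\label{mean}
\int_UF_{x,y}(aug)\,du=\varphi_\chi(a)F_{x,y}(g).
\end{equation}
It satisfies $\varphi_\chi(e)=1$ and $\varphi_\chi(\theta a)=\overline{\varphi_\chi(a)}$, and it is constant if and only if $\chi=\chi_0$.
\end{lem}
\pf The coefficient $\psi(g)=\langle\tau(g)x,y\rangle$ is analytic, so it extends holomorphically near $e$. Let $g^*$ denote here the adjoint of $g$ relative to $U$. Then $F_{x,y}(g)=\psi(g^*g)$ near $e$. As $g^*$ is antiholomorphic in $g$, the first formula holds near $e$, and hence everywhere.

The left side of (\ref{mean}) is a $U$-bi-invariant function $f$ of $a$, with $\partial_zf=\chi(z)f$ for $z\in\mathcal Z(\fg)$. The number $\partial_Pf(e)$ is unchanged when $P$ is replaced by its average under ${\rm Ad}\,U$, which is central. By $(*)$, $f$ is determined by $\chi$ and $f(e)$. This gives (\ref{mean}) and the last assertion. The symmetry follows from $F_{x,x}(\theta g)=\overline{F_{x,x}(g)}$, which is clear on (\ref{F}).\eop

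\paragraph{4. Currents on $X$.}
Contracting an $(R,R)$-current $S$ with a holomorphic $R$-vector field $v$ and the conjugate of another one $w$ gives a generalised function $S(v,w)$. We normalise it so that, for the current of integration on $Z=\{z_1=\dots=z_R=0\}$,
$$[Z](v,w)=dz(v)\,\overline{dz(w)}\,\delta(z),\qquad dz=dz_1\wedge\dots\wedge dz_R .$$
We write $S\geq0$ if every $S(v,v)$ is a positive measure. This holds for effective cycles.

For a current $S$ on $X$ and $v,w\in\Ext^R\fp$, we pull $S$ back to $G_\C$ and contract with the left-invariant fields $v,w$. Call the result $S_{v,w}$. These generalised functions determine $S$, and they satisfy $S_{v,w}(gk)=S_{kv,kw}(g)$ for $k\in K_\C$. An $R$-form $\eta$ with values in a unitary representation therefore defines a continuous $U$-invariant $(R,R)$-form $T^\eta$ on $X$, by
$$T^\eta_{v,w}=F_{\eta(v),\eta(w)} .$$
Put ${\rm tr}\,S=\sum S_{v,v}$, where $v$ runs over an orthonormal basis. Then ${\rm tr}\,T^\eta(e)=\|\eta\|^2$.

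For $a\in G_\C$ put $M_aS=\int_U(au)^*S\,du$, where the star is again pull-back. If $\eta$ takes values in an irreducible representation with infinitesimal character $\chi$, then (\ref{mean}) reads
\begin{equation}\label{eigen}
M_aT^\eta=\varphi_\chi(a)\,T^\eta .
\end{equation}

\section{Crofton forms and their degenerations}

\subsection{The form attached to $A_\fq$}

Let $\cB$ be the variety of Borel subgroups of $G_\C$, with its $U$-invariant probability measure $db$. Let $Z\subset\cB$ be the closure of a $K_\C$-orbit of codimension $R$. There are finitely many such orbits. Put
$$Y_{Z,b}=\{g\cdot o:g^{-1}b\in Z\},\qquad T_Z=\int_\cB[Y_{Z,b}]\,db .$$
For fixed $b$, the $Y_{Z,b}$ are the closures of the orbits of codimension $R$ of the Borel subgroup $b$ in $X$.

Elements of $\Ext^R\fp$ define $R$-vector fields on $\cB$. The inverse image of $[Y_{Z,b}]$ in $G_\C$ is the inverse image of $[Z]$ under the submersion $g\mapsto g^{-1}b$. Hence
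\begin{equation}\label{poisson}
(T_Z)_{v,w}(g)=\int_\cB[Z](v,w)(g^{-1}b)\,db=\int_\cB[Z](v,w)\;g^*(db).
\end{equation}
So $T_Z$ is a positive analytic $U$-invariant form, and its coefficients are Poisson integrals of measures carried by $Z$. Since $\int_U(au)^*(db)\,du=db$, we have $M_aT_Z=T_Z$ for all $a$. Recall also that a measure is determined by its Poisson integral. Indeed one can smooth it by convolution on $U$, and the measures $g^*(db)$ approximate every Dirac mass.

For a type $\fq$, let $Z_\fq\subset\cB$ be the inverse image of the closed $K_\C$-orbit through the origin of $G_\C/Q^-$. It is smooth and connected, of codimension $R=R(\fq)$. The corresponding varieties $Y_b$ are the translates of $Y_\fq$. We write $T_\fq=T_{Z_\fq}$.

Let $f:W\to X$ be a morphism from a smooth irreducible variety. By generic smoothness, $f$ is transverse to $Y_b$ for general $b$. Moreover
\begin{equation}\label{pull}
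f^*T_\fq=\int_\cB[f^{-1}Y_b]\,db,
\end{equation}
because both sides are the integral of $db$ along the fibres of the proper submersion $\{(x,b):f(x)\in Y_b\}\to W$. If $\dim W=R$, the integral $\int_Wf^*T_\fq$ is thus the number of points of $f^{-1}Y_b$ for general $b$.

\begin{prop}\label{crofton}
There is a non-zero $K$-map $\omega_\fq:\Ext^R\fp\to A_\fq$ such that $T^{\omega_\fq}=T_\fq$.
\end{prop}
By (V2), this fixes $\omega_\fq$ up to a scalar of modulus one.

\medskip
\pf Write $Z=Z_\fq$, and let $N$ be its normal bundle. The local cohomology sheaf $\mathcal H^R_Z(\mathcal O_\cB)$ is an irreducible $\mathcal D$-module. By Beilinson and Bernstein \cite{BB}, its space of sections $\mathcal M$ is an irreducible $(\fg,K)$-module with infinitesimal character $\chi_0$.

Take local coordinates in which $Z=\{z_1=\dots=z_R=0\}$. The sheaf is generated by the class $\epsilon$ of $1/(z_1\cdots z_R)$, with the relations $z_i\epsilon=0$ for $i\leq R$ and $\partial_j\epsilon=0$ for $j>R$. Under a change of coordinates, $\epsilon$ is divided by the normal Jacobian. So $s(v)=dz(v)\epsilon$ defines a $K$-map $s:\Ext^R\fp\to\mathcal M$. It is non-zero on $e(\fq)$.

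The order of the pole filters the sheaf, with quotients $\Ext^RN\otimes{\rm Sym}^jN$. The bundle $N$ comes from the homogeneous bundle on $K_\C/(K_\C\cap Q^-)$ with fibre $\fp/(\fq^-\cap\fp)$, whose weights are those of $\fu\cap\fp$. By the Borel--Weil theorem, $H^0(Z,\Ext^RN)\cong V(\fq)$, and all $K$-types of $\mathcal M$ are of the form described in (V1). Hence $\mathcal M\cong A_\fq$.

Fix $w\in\Ext^R\fp$. The generalised function $\overline{dz(w)}\,\delta(z)$ satisfies the relations of $\epsilon$ and has the same transformation law. Sending $\epsilon$ to it defines a map $x\mapsto x\cdot\bar w$ from $\mathcal M$ to generalised functions on $\cB$. This map commutes with holomorphic vector fields, and $s(v)\cdot\bar w=[Z](v,w)$. The analytic functions
$$\Pi_{x,w}(g)=\int_\cB(x\cdot\bar w)(g^{-1}b)\,db$$
on $U\backslash G_\C$ therefore satisfy $\partial_P\Pi_{x,w}=\Pi_{Px,w}$.

The sesquilinear form $\Pi_{x,w}(e)$ is $K$-invariant. By (V2) it equals $c\langle x,s(w)\rangle$ for a constant $c$, and $c>0$ as one sees by taking $x=s(w)$. By $(*)$ and Lemma \ref{dual}, $\Pi_{x,w}=cF_{x,s(w)}$. In view of (\ref{poisson}), we can take $\omega_\fq=\sqrt c\,s$.\eop

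\subsection{Averaging extracts the harmonic part}

We now take up Theorem \ref{T1}. Let $\eta$ be the restriction of $\omega_\fq$ to $\Ext^R\fp_H$, and put $T=T^\eta$. From here on the operators $M_a$ are those of $H_\C$. By (\ref{F}), (\ref{pull}) and Proposition \ref{crofton},
\begin{equation}\label{Tcyc}
T=\iota^*T_\fq=\int_\cB[C_b]\,db,\qquad C_b=\iota^{-1}Y_b .
\end{equation}
If the general $C_b$ is empty, then $\eta$ and all the $m(\fq,\fq')$ vanish and the theorem holds. We assume that it is not empty.

Embed the affine variety $X_H$ equivariantly in a projective space. There is a dense $H_\C$-stable Zariski open set $\cB'\subset\cB$ over which the $C_b$ are smooth of codimension $R$, their closures have constant degree, and the Chow forms of these closures define an equivariant morphism $\cB'\to\mathbb P(E)$. Here $E$ is a finite-dimensional $H_\C$-module, which we take to be spanned by these Chow forms. We use two classical facts. The Fubini--Study mass of an effective cycle is proportional to its degree. Convergence in the Chow variety implies weak convergence of currents \cite{Ba}.

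Since $h^{-1}C_b=C_{h^{-1}b}$, the first fact shows that
\begin{equation}\label{mass}
\hbox{the currents $h^*T$, $h\in H_\C$, have uniformly bounded mass.}
\end{equation}
Fix a probability measure $\mu$ on $H_\C$ which is $U_H$-bi-invariant and $\theta$-invariant, with a smooth compactly supported density that is positive at $e$. Put $M_\mu=\int M_a\,d\mu(a)$.

\begin{lem}\label{avg}
If $S$ is a weak limit of currents $M_aT$, $a\in H_\C$, then $M_\mu^nS$ converges pointwise to $T^{\eta^0}$. This applies in particular to $S=T$.
\end{lem}
\pf Decompose $A_\fq$ as a direct integral of irreducible representations $\tau_r$ of $H$. Then $\eta=\int\eta_r\,dr$ and $T=\int T^{\eta_r}dr$. By (\ref{F}), the coefficients of $T^{\eta_r}$ are $O(\|\eta_r\|^2)$, uniformly on compact sets. Let $\varphi_r$ be the function attached to $\tau_r$ by Lemma \ref{dual}. The number $\hat\mu(r)=\int\varphi_r\,d\mu$ is real.

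Fix $a$. The currents $(M_aM_{\theta a})^nT$ are averages of translates of $T$, so their masses are bounded by (\ref{mass}). Integrate their traces against the smooth measure $\mu*\mu$. By (\ref{eigen}) we get
$$\sup_n\int\hat\mu(r)^2\,|\varphi_r(a)|^{2n}\,\|\eta_r\|^2\,dr<\infty .$$
Thus $|\varphi_r(a)|\leq1$ for almost all $r$ with $\hat\mu(r)\eta_r\neq0$. This holds for every choice of $\mu$, and $\hat\mu(r)\to1$ as the support of $\mu$ shrinks to $U_H$. Letting $a$ run over a countable dense set, we conclude that $|\varphi_r|\leq1$ on $H_\C$ for almost all $r$ with $\eta_r\neq0$.

Return to our fixed $\mu$. For such $r$ we have $|\hat\mu(r)|<1$ unless $\varphi_r$ is constant near $e$, that is, unless $\tau_r$ has infinitesimal character $\chi_0$. By dominated convergence,
$$M_\mu^nM_aT=\int\hat\mu(r)^n\varphi_r(a)\,T^{\eta_r}dr$$
tends to $T^{\eta^0}$ at each point, uniformly in $a$. For fixed $n\geq1$, the value of $M_\mu^nS$ at a point is the pairing of $S$ with a test form. It is therefore continuous in $S$, and the lemma follows.\eop

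\subsection{Two degenerations}

\begin{lem}\label{pure}
There are numbers $c_{\fq'}\geq0$ such that $\eta^0=\bigoplus_{R(\fq')=R}c_{\fq'}^{1/2}\,\omega_{\fq'}$. Consequently $T^{\eta^0}=\sum c_{\fq'}T_{\fq'}$.
\end{lem}
\pf Choose a maximal torus and a Borel subgroup $B$ of $H_\C$ containing it. Let $\xi_0$ be an element of the open positive chamber which separates the weights of $E$. The top eigenspace of $\xi_0$ in $E$ is a single weight space killed by the positive root vectors, so all its lines are fixed by $B$. For general $b$, the Chow form of $C_b$ has a non-zero component in this eigenspace. Hence $e^{t\xi_0}C_b$ tends to a $B$-stable effective cycle as $t\to+\infty$. On $X_H$ this cycle is a combination of the finitely many closures of $B$-orbits of codimension $R$.

Integrate over $b$, by dominated convergence, and average over $U_H$. We find that $M_{\exp(-t\xi_0)}T$ tends to $\sum_Zn_ZT_Z$. Here $n_Z\geq0$, and $Z$ runs over the orbit closures of codimension $R$ in the flag variety of $H_\C$. This limit is fixed by $M_\mu$. Lemma \ref{avg} gives
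$$T^{\eta^0}=\sum_Zn_ZT_Z .$$

On the other hand, by (V2) and (V3), $\eta^0$ is a finite direct sum of forms $\omega_{\fq_i}\circ s_i$. Here $\fq_i$ is a type of $H$ with $R(\fq_i)\leq R$, and $s_i:\Ext^R\fp_H\to V(\fq_i)$ is a non-zero $K_H$-map. Apply Proposition \ref{crofton} to $H$. Since Poisson integrals determine measures,
$$\sum_i\,[Z_{\fq_i}](s_iv,s_iv)=\sum_Zn_Z\,[Z](v,v)\qquad(v\in\Ext^R\fp_H).$$
All terms are positive. If $s_iv\neq0$, the $i$-th term on the left is the square modulus of a non-zero holomorphic section on $Z_{\fq_i}$, so its support is the whole of $Z_{\fq_i}$. The right side is supported in codimension $R$. Therefore $R(\fq_i)=R$, and (V2) concludes the proof.\eop

\begin{lem}\label{mult}
We have $c_{\fq'}=m(\fq,\fq')$.
\end{lem}
\pf Write $m=m(\fq,\fq')$ and $W=W_{\fq'}$.

{\it Upper bound.} By (\ref{pull}), $\int_Wh^*T=m$ for every $h\in H_\C$. Hence $\int_WM_\mu^nT=m$ for all $n$. Lemmas \ref{avg} and \ref{pure} and Fatou's lemma give $c_{\fq'}\int_WT_{\fq'}\leq m$. Now $\int_WT_{\fq'}$ is an integer, by (\ref{pull}) applied to $H$. It is not zero, because the tangent space of $W$ at $o$ is $\fu'\cap\fp_H$ and $\omega_{\fq'}(e(\fq'))\neq0$. So $c_{\fq'}\leq m$.

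{\it Lower bound.} Let $\xi'$ define $\fq'$, and put $a_t=e^{-t\xi'}$. This element fixes $o$ and contracts $W$ to $o$. For $b\in\cB'$ the cycles $a_tC_b$ have a limit $C_b^\infty$ in the Chow variety, since $\xi'$ is diagonalisable on $E$ with real eigenvalues. We claim that, for general $b$,
\begin{equation}\label{incl}
[C_b^\infty]\geq m\,[Y_{\fq'}]\quad\hbox{on }X_H .
\end{equation}

The map $v\mapsto e^v\cdot o$ from $\fp_H$ to $X_H$ commutes with $a_t$. It is a chart on a product $O^+\times O^-$ of small balls in $\fu'\cap\fp_H$ and in $\fq'^-\cap\fp_H$. It sends $O^+\times\{0\}$ into $W$, and $\{0\}\times O^-$ onto an open piece of $Y_{\fq'}$.

A general $C_b$ meets $W$ transversally in $m$ points. After replacing $C_b$ by some $a_{t_0}C_b$, these points lie in $O^+\times\{0\}$. Then $C_b$ contains $m$ disjoint graphs $\{(f_i(y),y):y\in O\}$ over a smaller ball $O\subset O^-$. The eigenvalues of $\xi'$ on $\fq'^-$ are at most $0$, so $a_t^{-1}O\subset O$ for $t\geq0$. Thus $a_tC_b$ contains the $m$ disjoint graphs over $O$ of the maps $y\mapsto a_tf_i(a_t^{-1}y)$. These maps tend uniformly to $0$. The irreducible variety $Y_{\fq'}$ therefore has multiplicity at least $m$ in $C_b^\infty$, which proves (\ref{incl}).

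Integrating over $b$ and averaging over $U_H$, we see that $M_{a_t^{-1}}T$ tends to a current $S\geq mT_{\fq'}$. The operator $M_\mu$ preserves positivity and fixes $T_{\fq'}$. Lemma \ref{avg} gives $T^{\eta^0}\geq mT_{\fq'}$. Evaluate at $o$ on $e(\fq')$. The other types do not contribute, by (V3), and so $c_{\fq'}\geq m$.\eop

Lemmas \ref{pure} and \ref{mult} give the formula of Theorem \ref{T1}. If $m(\fq,\fq')>0$, the formula shows that $\omega_\fq$ is non-zero on $V(\fq')$, which means that $V(\fq')$ is not orthogonal to $V(\fq)$. Conversely, in that case $\omega_\fq(e(\fq'))\neq0$. The restriction of $T$ to $W_{\fq'}$ is then non-zero at $o$, so $m(\fq,\fq')=\int_{W_{\fq'}}T>0$. This completes the proof of Theorem \ref{T1}.

\section{Cup-products and restrictions}

\subsection{Small eigenvalues}\label{small}

The form $\eta$ of Section 3 will appear as a limit of closed forms on congruence quotients of $D_H$. We must show that exact forms with small eigenvalues contribute nothing to $\eta^0$ in the limit.

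For classical groups we use the following form of the weak transfer to $GL(N)$. It comes from the work of Arthur \cite{Ar} and Mok \cite{Mok}. For groups that are not quasi-split see Shin \cite{Sh}, and also \cite{BC} in the orthogonal case. The one hypothesis of \cite{Sh}, the twisted weighted fundamental lemma, has been proved by Halleck-Dub\'e \cite{HD}.

\begin{thm}[weak transfer]\label{transfer}
Take a discrete automorphic representation of a classical group, one of the factors of the group, and a real place. Regard the infinitesimal character, through the standard representation of the dual group, as a multiset $\zeta$ of $N$ complex numbers. There are unitary cuspidal representations $\pi_i$ of groups $GL(n_i)$ and integers $d_i$, with $\sum n_id_i=N$, such that $\zeta$ consists of the numbers
$$k+s+j,\qquad j=\tfrac{d_i-1}2,\ \tfrac{d_i-3}2,\ \dots,\ \tfrac{1-d_i}2 .$$
Here $(z/\bar z)^k(z\bar z)^s$, with $k\in\frac12\Z$, runs over the characters of $\C^\times$ in the Langlands parameter of $\pi_i$ at that place.
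\end{thm}
Since $\pi_i$ is unitary, its family of pairs $(k,s)$ is stable under $s\mapsto-\bar s$. By \cite{LRS,MS}, $|{\rm Re}\,s|\leq\frac12-\frac1{N^2+1}$.

\begin{lem}\label{gap}
Assume that $\bH$ is classical or that $D_H$ is Hermitian. There are a constant $C$ and invariant differential operators $P_1,\dots,P_l$ on forms, each lowering the degree, such that
$$\|\beta\|^2\leq C\sum_i\|P_i\beta\|^2$$
for every closed $R$-form $\beta$ on a congruence quotient of $D_H$ which is a sum of eigenforms with eigenvalues in $(0,1]$. In the Hermitian case we require each Hodge component of $\beta$ to be closed.
\end{lem}
\pf {\it Hermitian case.} Let $d=\dim_\C D_H$, let $\varpi$ be the K\"ahler form, and let $\Lambda$ be the adjoint of multiplication by $\varpi$. We take $P_1=\Lambda$. If $R>d$, it is injective on $R$-forms and we are done. Otherwise we may assume that $\beta$ has pure Hodge type. Write $\beta=\beta_0+\varpi\wedge\beta_1$ with $\beta_0$ primitive. As $\beta$ is exact,
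$$0=\int\beta\wedge\bar\beta\wedge\varpi^{d-R}=\int\beta_0\wedge\bar\beta_0\wedge\varpi^{d-R}+\int\beta_1\wedge\bar\beta_1\wedge\varpi^{d-R+2}.$$
The pointwise Hodge--Riemann relations bound $\|\beta_0\|$ by a multiple of $\|\beta_1\|$, and this by a multiple of $\|\Lambda\beta\|$.

{\it Classical case.} We use the metric given by the trace forms of the standard representations. (The components $\alpha_\fq$ and the norms $|\cdot|$ do not depend on this choice.) We may assume that $\beta$ takes values in an irreducible representation. Let $\chi$ be its infinitesimal character, with parameter $\zeta$. The eigenvalue of $\beta$ is $t=(\rho,\rho)-(\zeta,\zeta)$, with $0<t\leq1$.

Let $z_1,\dots,z_l$ be polynomial generators of $\mathcal Z(\fh)$ killed by $\chi_0$. We claim that
\begin{equation}\label{loj}
t\leq C\sum_i|\chi(z_i)|^2 .
\end{equation}
As $\rho$ is regular, the $\chi(z_i)$ are local coordinates at $\zeta=\rho$. Outside any neighbourhood of the Weyl orbit of $\rho$, the right side is bounded below. It is therefore enough to prove $t\leq\|\zeta-\rho\|^2$ for $\zeta$ close to $\rho$.

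Consider one factor and one place. The entries $\rho_h$ of $\rho$ lie in $\frac12\Z$. They are distinct, except that $0$ occurs twice for even orthogonal groups. Suppose that $\zeta_h=k+s+j$ is close to $\rho_h$. The bound on ${\rm Re}\,s$ forces $k+j=\rho_h$. If ${\rm Re}\,s\neq0$, then $k-\bar s+j$ is a second entry of $\zeta$ close to $\rho_h$, so $\rho_h=0$. Hence ${\rm Re}\,(\rho,\zeta-\rho)=0$, and $t=-{\rm Re}\,(\zeta-\rho,\zeta-\rho)\leq\|\zeta-\rho\|^2$. This proves (\ref{loj}).

On the projective resolution $\cU(\fh)\otimes_{\cU(\fk_H)}\Ext^*\fp_H$ of the trivial module \cite[Ch.~I]{BW}, multiplication by $z_i$ lifts the zero map, so it is null-homotopic. Thus $z_i=dP_i+P_id$ on forms, for an invariant differential operator $P_i$ of degree $-1$. Since $\beta$ is closed,
$$t\,\|\beta\|^2\leq C\sum_i\|z_i\beta\|^2=C\sum_i\|dP_i\beta\|^2\leq C\,t\sum_i\|P_i\beta\|^2 .$$
It remains to divide by $t$.\eop

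Let $\eta_n$ and $\eta$ be $R$-forms with values in unitary representations of $H$. We write $\eta_n\to\eta$ if
$$\langle hP\eta_n(v),P'\eta_n(w)\rangle\to\langle hP\eta(v),P'\eta(w)\rangle$$
for all $h\in H$, $P,P'\in\cU(\fh)$ and $v,w\in\Ext^R\fp_H$. By the Cauchy--Schwarz inequality, these functions of $h$ are then bounded uniformly in $n$.

\begin{prop}\label{limit}
Assume that $\bH$ is classical or that $D_H$ is Hermitian. Let each $\eta_n$ be a finite direct sum of closed $R$-forms on congruence quotients of $D_H$, with closed Hodge components in the Hermitian case. Suppose that $\eta_n\to\eta$, and that $\eta^0$ takes values in a sum of modules $A_{\fq'}$ with $R(\fq')=R$. Then $\|\eta_n^0\|\to\|\eta^0\|$, and $\|(\eta^0_n)_{\fq'}\|\to\|(\eta^0)_{\fq'}\|$ for every type $\fq'$ of degree $R$.
\end{prop}
\pf In every unitary representation, $e^{-t\Delta}$ is convolution with the same integrable kernel on $H$ \cite{BM}. So for each invariant differential operator $P$, the Laplace transform of the spectral measure of $P\eta_n$ tends to that of $P\eta$. These measures therefore converge weakly.

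Let $E_\varepsilon$ be the spectral projector of $\Delta$ on $[0,\varepsilon]$, with $\varepsilon\leq1$. It commutes with $P$. Put $\beta_{n,\varepsilon}=E_\varepsilon\eta_n-\eta_n^0$. By Lemma \ref{gap},
$$\limsup_n\|\beta_{n,\varepsilon}\|^2\leq C\sum_i\|E_\varepsilon P_i\eta\|^2 .$$
As $\varepsilon\to0$, the right side tends to $C\sum\|P_i\eta^0\|^2$. This is zero by (V2), because $P_i\eta^0$ has degree less than $R$.

Now let $P$ be the identity, or the projector on $V(\fq')$. By (V2) and (V3), the latter sends a harmonic form to its component of type $\fq'$. For all but countably many $\varepsilon$,
$$\|P\eta_n^0\|^2+\|P\beta_{n,\varepsilon}\|^2=\|E_\varepsilon P\eta_n\|^2\longrightarrow\|E_\varepsilon P\eta\|^2 .$$
Letting $\varepsilon\to0$ gives $\|P\eta_n^0\|\to\|P\eta^0\|$.\eop

\subsection{Hecke translates}

Let $a_n$ tend to infinity, and write $\Gamma a_n\Gamma$ as a disjoint union of $d_n$ cosets $\Gamma\gamma_i$, with $\gamma_i\in a_n\Gamma$. Let $f$ be a continuous function on $\Gamma\backslash\bG(\R)^0$ which is invariant under the centre. By equidistribution of Hecke points \cite{COU,EO},
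\begin{equation}\label{hecke}
f^{(n)}(x):=\frac1{d_n}\sum_if(\gamma_ix)\longrightarrow\int f\qquad\hbox{for all }x .
\end{equation}
The references treat $\Q$-simple groups. The general case follows by passing to a subgroup of finite index which is a product.

\medskip\noindent{\it Proof of Theorem \ref{T4}.} As a form with values in $L^2(\Gamma\backslash\bG(\R)^0)$, the harmonic representative of $\alpha$ is $|\alpha|\,\omega_\fq$, in some isometric copy of $A_\fq$. Let $\eta$ be its restriction to $\Ext^R\fp_H$, and put
$$\eta_n=d_n^{-1/2}\bigoplus_i{\rm res}\,\gamma_i^*\alpha .$$
The coefficient $\langle hP\eta_n(v),P'\eta_n(w)\rangle$ is the mean of $f^{(n)}$ over the closed $\bH(\R)^0$-orbit of the origin, where
$$f(x)=(P\alpha(v))(xh)\;\overline{(P'\alpha(w))(x)} .$$
By (\ref{hecke}) and dominated convergence, $\eta_n\to\eta$. In the Hermitian case $V(\fq)$ has a single Hodge type, and hence so has $\eta_n$. Theorem \ref{T1} shows that Proposition \ref{limit} applies, and it computes $\eta^0$. We obtain
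$$\frac1{d_n}\sum_i\|({\rm res}\,\gamma_i^*\alpha)_{\fq'}\|^2\longrightarrow m(\fq,\fq')\,|\alpha|^2\,\|\omega_{\fq'}\|^2 .$$
This is the limit formula, and with Theorem \ref{T1} it shows that the condition is sufficient. If $V(\fq')$ is orthogonal to $V(\fq)$, every form ${\rm res}\,g^*\alpha$ vanishes on $V(\fq')$ at each point, and so does its harmonic part.\eop

\noindent{\it Proof of Theorem \ref{T2}.} We apply Theorem \ref{T1} to the diagonal $G\subset G\times G$ and to the type $\fq_1\times\fq_2$. By (\ref{poisson}), its cocycle is the exterior product of $\omega_{\fq_1}$ and $\omega_{\fq_2}$. By definition $m(\fq_1\times\fq_2,\fq)=m(\fq_1,\fq_2;\fq)$. The adjoint of the diagonal map $\fp\to\fp\oplus\fp$ is the sum, so Theorem \ref{T1} gives the equivalence of 2 and 3. Condition 1 implies 2 pointwise, as above.

Choose a common level $\Gamma$ and put $\eta_n=d_n^{-1/2}\bigoplus_i\alpha_1\wedge\gamma_i^*\alpha_2$. By the Leibniz rule, each coefficient of $\eta_n$ is a fixed finite sum of integrals $\int f_1f_2^{(n)}$, and these tend to $\int f_1\int f_2$. So $\eta_n$ tends to the restriction of $|\alpha_1||\alpha_2|\,\omega_{\fq_1\times\fq_2}$ to the diagonal. Each $\alpha_1\wedge\gamma_i^*\alpha_2$ is a translate of $\alpha_1\wedge a_n^*\alpha_2$ by an element of $\Gamma$, so their components have the same norms. Proposition \ref{limit} now gives the limit formula, and hence that 3 implies 1. It also shows that the total square norm and the sum of the square norms of the strongly primitive components have the same limit. This is the last assertion.\eop

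\noindent{\bf Remark.} In the Hermitian case the congruence condition played no role, and \cite{EO} covers all arithmetic subgroups. Theorems \ref{T2} and \ref{T4} then hold for non-congruence subgroups as well.

\subsection{Unitary and orthogonal groups}\label{LR}

We finally prove Theorem \ref{T3}. Let $n=p+q$, and let ${\rm Gr}$ be the Grassmannian of $q$-planes in $\C^n$, with base point $B_0=\C^q$. The element $\xi$ defines opposite parabolic subgroups $\tilde Q=\tilde L\tilde N$ and $\tilde Q^-$ of $GL(n,\C)$. Its eigenvalues on the tangent space at $B_0$ are the $x_i-y_j$. Hence the closure $\Omega_\fq$ of $\tilde Q^-B_0$ is a Schubert variety with diagram $\lambda$, and $\Sigma_\fq=\tilde NB_0$ is a Schubert cell whose closure has the dual class. To see this, use a Borel subgroup of $\tilde Q$ whose intersection with $\tilde L$ fixes $B_0$. Transposing all diagrams does not change Littlewood--Richardson coefficients, so we need not fix a convention.

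\paragraph{The unitary case.}
Define $\Omega'_\fq$ and $\Sigma'_\fq$ in the same way in the Grassmannian ${\rm Gr}'$ of $p$-planes. Their diagram is $\nu$. The space $X$ is the open set of complementary pairs in ${\rm Gr}\times{\rm Gr}'$. We have
$$Y_\fq=(\Omega_\fq\times\Omega'_\fq)\cap X,\qquad W_\fq=\Sigma_\fq\times\Sigma'_\fq .$$
In each case the left side is closed in the irreducible right side, and has the same dimension. For $W_\fq$ we use that orbits of unipotent groups in affine varieties are closed. The intersection defining $m(\fq_1,\fq_2;\fq)$ is thus a product of two intersections. By Kleiman's transversality theorem in each factor, it has $c^\lambda_{\lambda_1\lambda_2}c^\nu_{\nu_1\nu_2}$ points.

\paragraph{The orthogonal case.}
Now $G_\C=SO(n,\C)$, and $X$ is a double cover of the set of non-degenerate planes in ${\rm Gr}$. Let $\kappa\in S(O(p)\times O(q))$ lie outside the identity component. The same comparison of dimensions shows that $W_\fq$ maps isomorphically onto $\Sigma_\fq$. It also shows that the inverse image of $\Omega_\fq$ is $Y_\fq\cup\kappa Y_{\kappa^{-1}\fq}$. The types $\fq$ and $\kappa^{-1}\fq$ have the same partition, and they are exchanged by an element of $\bG(\Q)$, by weak approximation.

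In view of Theorem \ref{T2}, it suffices to prove that
\begin{equation}\label{triple}
g_1\Omega_{\fq_1}\cap g_2\Omega_{\fq_2}\cap\Sigma_\fq
\end{equation}
is non-empty for general $g_1,g_2\in SO(n,\C)$ if and only if $c^\lambda_{\lambda_1\lambda_2}\neq0$. For such $g_1,g_2$ the set (\ref{triple}) is finite. Its expected dimension is zero, so an isolated point persists when $g_1,g_2$ are perturbed. Perturbing in $GL(n,\C)$ gives one implication. For the other, it is enough to find one pair in $SO(n,\C)$ for which (\ref{triple}) has an isolated point.

Suppose that $c^\lambda_{\lambda_1\lambda_2}\neq0$. Call a complete flag $F$ isotropic if $F_i^\perp=F_{n-i}$ for all $i$. The varieties $\Omega_{\fq_1}$ and $\Omega_{\fq_2}$ are Schubert varieties for isotropic flags. The orbit $\tilde QB_0$ fibres over $\tilde LB_0$, with fibres the $\tilde L$-translates of $\Sigma_\fq$. Choose an isotropic flag $F$ refining the flag of $\tilde Q$. Its stabiliser fixes a point of the base. The fibre $\Sigma$ over that point is a Schubert cell for $F$.

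We use an observation of Sottile \cite{So}; see also \cite{BK}. As $n$ is odd, $\C^n={\rm Sym}^{n-1}\C^2$ has an invariant quadratic form, for which the osculating flags of the rational normal curve are isotropic. Moreover $SO(n,\C)$ is transitive on isotropic flags. By Eisenbud and Harris \cite[Theorem 2.3]{EH}, Schubert varieties for osculating flags at distinct points intersect in the expected dimension. We can therefore choose $g_1,g_2\in SO(n,\C)$ so that $J=g_1\Omega_{\fq_1}\cap g_2\Omega_{\fq_2}$ meets every Schubert variety of $F$ in the expected dimension.

Then $J$ misses the boundary of $\Sigma$, and $J\cap\Sigma$ is finite and non-empty. Every component of $J\cap\tilde QB_0$ has dimension at least $\dim\tilde LB_0$. A component meeting $\Sigma$ is therefore generically finite and dominant over $\tilde LB_0$. The orbit of $B_0$ under $L=\tilde L\cap SO(n,\C)$ is open in $\tilde LB_0$, since both have tangent space $\fl\cap\fp$. Hence $J\cap\ell\,\Sigma_\fq$ has an isolated point for some $\ell\in L$. The pair $(\ell^{-1}g_1,\ell^{-1}g_2)$ has the required property, and Theorem \ref{T3} is proved.\eop

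\noindent{\bf Remark.} The parity condition cannot be dropped. For $SO(2,4)$, the classes with partition $(2)$ have Hodge type $(2,0)$ or $(0,2)$. Those with partition $(3,1)$ have Hodge type $(3,1)$ or $(1,3)$. The latter never occur in a product of two of the former, although $c^{(3,1)}_{(2),(2)}=1$.

\end{document}
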